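\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand\labelenumi{(\roman{enumi})}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}_{g,0}(X,e)}
\newcommand{\e}{\mathbf{e}}
\newcommand{\me}{\widetilde{\alpha}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\Sym}{Sym}

\title{Terminal and higher rational singularities of the moduli space of curves on hypersurfaces in quadratically many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X\subset\PP^n_\C$ be any smooth hypersurface of degree $d$ with $n\ge d^2$. For every genus $g$ and all large $e$, we prove that the moduli space of degree $e$ maps from smooth genus $g$ curves to $X$ is a local complete intersection of the expected dimension with terminal singularities. Its singularities are in fact $k$-rational, with $k$ growing linearly in $e$. In positive genus, the bound on $n$ cannot be lowered by more than $2d-4$. The proof is a circle method over $\C$ in which the positivity of a Hodge bundle replaces Weyl differencing.
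\end{abstract}

\tableofcontents

\section{Introduction}

Analytic number theory supplies some of the few tools that apply to curves on \emph{every} smooth hypersurface. They usually require a number of variables that is exponential in the degree. In this paper we show that, for the study of singularities, the correct number is quadratic in every genus.

Let $X\subset\PP^n_\C$ be a smooth hypersurface of degree $d\ge2$. Let $\M$ be the stack of maps of degree $e\ge1$ from smooth projective curves of genus $g$ to $X$. Its expected dimension is
\[
\bar\mu=(n+1-d)e+(n-4)(1-g).
\]
When $X$ is general and $g=0$, Riedl and Yang \cite{RY} proved that this is the dimension for $n\ge d+2$, and Starr \cite{St} obtained canonical singularities for $n\ge d+e$. For arbitrary smooth $X$, the dimension was determined in an exponential range by Browning--Vishe \cite{BV} and Browning--Sawin \cite{BS} in genus zero, and by Hase-Liu \cite{HL1} in higher genus. Following work on canonical singularities in genus zero \cite{Gl}, Glas and Hase-Liu \cite{GHL} proved that $\M$ is terminal when
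\[
n+1>2^{d-2}(d-1)(4d^2-4d+3)
\]
and $e$ exceeds a bound which for $g\ge2$ has order $2^dd^5g$.

Sawin \cite{Sa} and Hase-Liu \cite{HL2} have reduced the number of variables in the function field circle method by studying the singular loci of the phases. A quadratic range for irreducibility, due to Hase-Liu, is announced in \cite{Mi}. Yu \cite{Yu} proved that the Fano scheme of lines is normal for $n\ge d+2$. These results do not address terminal singularities.

Define
\begin{equation}\label{eq:kappa}
\gamma=\left\lfloor\frac{e-2g}{d-1}\right\rfloor+1-g,
\qquad
\kappa=\frac{n+1-d^2}{d}\,\gamma-(d-1)g.
\end{equation}
For $n\ge d^2$, the number $\kappa$ grows linearly with $e$. Our main result uses the $k$-rational singularities of Friedman and Laza \cite{FL}. These are the usual rational singularities for $k=0$, and the condition becomes stronger as $k$ increases.

\begin{thm}\label{thm:main}
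Let $X\subset\PP^n_\C$ be a smooth hypersurface of degree $d\ge2$ with $n\ge d^2$, and let $k$ be an integer with $0\le k<\kappa$. Then $\M$ is a local complete intersection of pure dimension $\bar\mu$ with $k$-rational singularities. Its singular locus has codimension at least $2k+2$, and every divisor centred in the singular locus has discrepancy at least $k$.
\end{thm}

\begin{cor}\label{cor:terminal}
For every smooth $X$, the stack $\M$ has terminal singularities if
\[
\begin{cases}
n\ge d^2\text{ and }e\ge d^3g, &\text{when } g\ge1,\text{ or}\\
n\ge 2d^2-1\text{ and }e\ge 2dg, &\text{when } g\ge1,\text{ or}\\
n\ge d^2\text{ and }e\ge d(d-1), &\text{when } g=0,\text{ or}\\
n\ge d^2+d\text{ and }e\ge1, &\text{when } g=0.
\end{cases}
\]
\end{cor}

\begin{proof}
In the four cases, $\gamma$ is at least $(d^2+d-1)g+1$, $g+1$, $d+1$ and $1$, respectively. Each of these bounds gives $\kappa>1$, so we may take $k=1$.
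\end{proof}

This contains the main theorem of \cite{GHL}. That paper suggests that discrepancies larger than $k$ should be accessible when $n$ is large compared with $d^k2^d$. Theorem~\ref{thm:main} gives them with $n$ independent of $k$.

Neither the quadratic order in $d$ nor the linear growth in $e$ can be improved.

\begin{thm}\label{thm:fermat}
Let $X\subset\PP^n_\C$ be the Fermat hypersurface of degree $d\ge2$, with $n\ge3$. Assume $e\ge2g$ and $(d-2)e+g\ge2$, and put
\[
\delta=(n-d^2+2d-3)e-(n+d-3)(g-1).
\]
If $\M$ has pure dimension $\bar\mu$ and canonical singularities, then $\delta\ge1$, and some divisor centred in the singular locus has discrepancy at most $\delta-1$.
\end{thm}

For $g\ge1$, the inequality $\delta\ge1$ forces $n\ge d^2-2d+4$. So the bound $n\ge d^2$ in Theorem~\ref{thm:main} is optimal for $d=2$ and within $2d-4$ of optimal in general. We do not know whether the theorem extends to $d^2-2d+4\le n<d^2$ for large $e$; Remark~\ref{rem:barrier} explains why our method stops at $d^2$. We also do not claim that the lower bounds on $e$ are optimal.

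The case $g=0$, $e=1$ concerns the Fano scheme of lines $F_1(X)$. Write $h^{p,q}=\dim\operatorname{Gr}_F^pH^{p+q}(F_1(X),\C)$.

\begin{cor}
Let $k\ge0$. If $d\ge3$ and $n+1>d(d+k)$, then $F_1(X)$ has $k$-rational singularities, and $h^{p,q}=h^{q,p}=h^{\bar\mu-p,\bar\mu-q}$ for $0\le p\le k$ and all $q$.
\end{cor}

\begin{proof}
Here $\gamma=1$, so $\kappa>k$. The symmetries hold for every projective local complete intersection with $k$-rational singularities \cite{FL}.
\end{proof}

\subsection*{Outline}
Let $F$ be an equation of $X$. Fix a curve $C$ of genus $g$ and a line bundle $L$ of degree $e\ge2g$ on it. Put
\[
N=n+1,\qquad A=H^0(C,L)^N,\qquad R=H^0(C,L^{d}),
\]
\[
h=h^0(C,L)=e+1-g,\qquad r=\dim R=de+1-g.
\]
Then $F$ defines a polynomial map $F\colon A\to R$. We deduce Theorem~\ref{thm:main} from the following bound on the minimal exponent $\me$, an invariant recalled in Section~\ref{sec:prelim}.

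\begin{prop}\label{prop:exponent}
Suppose that $n\ge d^2$ and $\kappa>0$. Let $f\in A$ generate $L$ and satisfy $F(f)=0$. Then $F^{-1}(0)$ has codimension $r$ at $f$, and $\me_f(F^{-1}(0))\ge r+\kappa$.
\end{prop}

Instead of counting points on jet schemes, we estimate complex oscillatory integrals with phases $F_\beta=\beta\circ F$, for $\beta\in R^\vee$. They are all dominated by a Gaussian integral $S(F_\beta)$. The main point is that $S(G)$ is positive for every form $G$, and that $-\log S(G)$ is plurisubharmonic in $G$.

This has two uses. First, the integrability of $S(F_\beta)$ can be tested on divisorial valuations. Second, the maximum principle lets us remove the variables one block of $N$ at a time, filtering $A$ by the order of vanishing at a general point of $C$. Each block saves an exponent $N/d$ and has to account for $d$ coordinates of $\beta$. This is the source of the condition $N>d^2$.

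The blocks resemble those in the weighted degeneration of \cite{HL2}. The exponent $N/d$ is that of the bound of Musta\c{t}\u{a} and Popa \cite{MP} for the minimal exponent of a single form.

\section{Preliminaries}\label{sec:prelim}

\subsection{Properties of the minimal exponent}
Let $\Phi$ be a non-zero holomorphic germ vanishing at a point $P$. Its minimal exponent $\me_P(\Phi)$ is the negative of the largest root of the reduced Bernstein--Sato polynomial. It is $\infty$ if $d\Phi(P)\ne0$. We use the following results.

\begin{itemize}
\item[(E1)] If $Y$ is a smooth subvariety through $P$ and $\Phi|_Y\neq0$, then $\me_P(\Phi)\ge\me_P(\Phi|_Y)$ \cite[Theorem~E]{MP}.
\item[(E2)] If $M=\{\phi_1=\dots=\phi_r=0\}$ has codimension $r$ in a smooth variety, then by \cite{CDMO} its minimal exponent is
\[
\me_P(M)=\min_{y\in\C^r\setminus0}\me_{(P,y)}\Bigl(\sum y_i\phi_i\Bigr).
\]
By \cite{CDM}, $M$ has $k$-rational singularities near $P$ if and only if $\me_P(M)>r+k$. In that case its singular locus has codimension at least $2k+2$ near $P$.
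\item[(E3)] Suppose that $\Gamma(s+1)^{-1}\int\psi|\Phi|^{2s}$ continues holomorphically to $\operatorname{Re}s>-\sigma$ for all test functions $\psi$ supported in some neighbourhood of $P$. Then $\me_P(\Phi)\ge\sigma$. This is due to Davis, L\H{o}rincz and Yang \cite[Theorem~1.1]{DLY}.
\end{itemize}

We also use inversion of adjunction \cite{EM}. Let $M$ be a normal local complete intersection of codimension $r$ in a smooth variety $Y$, and let $M'\subset M$ be a normal Cartier divisor. Then minimal log discrepancies satisfy
\begin{equation}\label{eq:adj}
\mld(W;M)=\mld(W;Y,rM),\qquad \mld(W;M')=\mld(W;M,M'),
\end{equation}
where $W$ is a proper closed subset of $M$ and of $M'$, respectively.

\begin{lem}\label{lem:discrepancy}
Let $M$ be a local complete intersection with $k$-rational singularities. Every divisor $E$ centred in the singular locus of $M$ has log discrepancy at least $k+1$.
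\end{lem}

\begin{proof}
For $k=0$ this holds because rational Gorenstein singularities are canonical. Let $k\ge1$, let $W$ be the centre of $E$, and work near a smooth point $P$ of $W$, with equations $\phi_1,\dots,\phi_r$ as in (E2).

Since $\dim T_PM>\dim W$, there is a function $\phi_{r+1}$ vanishing on $W$ whose differential is non-zero on $T_PM$. It defines a Cartier divisor $M'\subset M$, which is singular along $W$. The function $\sum_{i\le r+1}y_i\phi_i$ has non-zero differential at $(P,y)$ if $y_{r+1}\ne0$. At the points with $y_{r+1}=0$ we apply (E1), and obtain
\[
\me_P(M')\ge\me_P(M)>(r+1)+(k-1).
\]
So $M'$ has $(k-1)$-rational singularities near $P$, and $\mld(W;M')\ge k$ by induction. By \eqref{eq:adj}, the log discrepancy of $E$ is at least $k+\ord_E\phi_{r+1}\ge k+1$.
\end{proof}

\subsection{Reduction to a fixed curve and line bundle}\label{sec:reduction}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Proposition~\ref{prop:exponent}]
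Since $\kappa>0$, we have $\gamma\ge1$ and hence $e\ge2g$. Therefore $H^1(C,L)=H^1(C,L^d)=0$ for all $(C,L)$. The spaces $A$ and $R$ thus form vector bundles over the smooth stack of pairs $(C,L)$, which has dimension $4g-4$.

The tuples that generate $L$ form the smooth open substack $\mathcal M_{g,0}(\PP^n,e)$ of the first bundle. Inside it, $\M$ is locally cut out by the $r$ equations $F=0$. By Proposition~\ref{prop:exponent} these have codimension $r$ in each fibre. So $\M$ is a local complete intersection of pure dimension $Nh+4g-4-r=\bar\mu$.

On a smooth atlas, (E1) applied to the fibres shows that the minimal exponent is everywhere at least $r+\kappa>r+k$. The theorem follows from (E2) and Lemma~\ref{lem:discrepancy}.
\end{proof}

\subsection{Two further tools}
The first is the non-vanishing of Wronskians in characteristic zero.

\begin{lem}\label{lem:wronskian}
Let $W$ be a $j$-dimensional space of sections of a line bundle on $C$. For all but finitely many $q\in C$, no non-zero element of $W$ vanishes to order at least $j$ at $q$.
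\end{lem}

The second is the valuative criterion of Boucksom, Favre and Jonsson \cite[Theorem~5.5]{BFJ}. For a prime divisor $E$ on a smooth modification of a manifold $U$, let $a(E)$ be its log discrepancy. For a plurisubharmonic function $\varphi$ on $U$, let $v_E(\varphi)$ be the generic Lelong number of its pullback along $E$. Near a general point of $E=\{t=0\}$, Siu's decomposition gives
\begin{equation}\label{eq:siu}
\varphi\le v_E(\varphi)\log|t|+O(1).
\end{equation}

\begin{lem}\label{lem:bfj}
Let $\varphi$ be plurisubharmonic and $\phi$ holomorphic on $U$. Suppose there is $\ep>0$ such that $(1+\ep)v_E(\varphi)\le\ord_E\phi+a(E)$ for all $E$. Then $|\phi|^2\exp(-2\varphi)$ is locally integrable.
\end{lem}

\section{Setup of the circle method}\label{sec:setup}

Fix $f$ as in Proposition~\ref{prop:exponent} and a real number $0<\kappa'<\kappa$. Give all vector spaces Hermitian norms, and write $\e(z)=\exp(z-\bar z)$. For $\psi\in C_c^\infty(A)$ and $\beta\in R^\vee$, put
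\[
S_\psi(\beta)=\int_A\psi(x)\,\e(F_\beta(x))\,dx.
\]
This is the Fourier transform of the measure $F_*(\psi\,dx)$ on $R$.

Call $\beta_0\in R^\vee\setminus0$ \emph{good} if there are a neighbourhood $\Omega$ of $f$, an open $\C^\times$-stable set $\mathfrak C\ni\beta_0$, an integer $p$, and a bounded measurable function $T\ge0$ on $\mathfrak C$ such that
\begin{equation}\label{eq:good}
|S_\psi(\beta)|\le\|\psi\|_{C^p}\,T(\beta)\quad\bigl(\psi\in C_c^\infty(\Omega),\ \beta\in\mathfrak C\bigr),
\qquad
\int_{\mathfrak C}T(\beta)\|\beta\|^{2\kappa'}d\beta<\infty.
\end{equation}
Call $\beta_0$ \emph{major} if $dF_{\beta_0}(f)\ne0$, and \emph{minor} if $dF_{\beta_0}(f)=0$. Repeated integration by parts shows that a major $\beta_0$ is good, with $T(\beta)$ a multiple of $(1+\|\beta\|)^{-p}$ for large $p$. Sections~\ref{sec:minor} and~\ref{sec:together} treat the remaining case.

\begin{prop}\label{prop:minor}
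Every minor $\beta_0$ is good.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:exponent}, assuming Proposition~\ref{prop:minor}]
By compactness of $\PP(R^\vee)$, we may take $\mathfrak C=R^\vee\setminus0$ in \eqref{eq:good}. Then $S_\psi$ is integrable, so $F_*(\psi\,dx)$ has bounded density. Near $f$, the set $\{\|F\|\le\ep\}$ therefore has volume $O(\ep^{2r})$. It contains a tube of radius $\gg\ep$ around $F^{-1}(0)$, so $F^{-1}(0)$ has codimension $r$ at $f$.

Let $\Phi(x,\beta)=F_\beta(x)$, let $\Psi\in C_c^\infty(\Omega\times(R^\vee\setminus0))$, and put $J(\lambda)=\int\Psi\,\e(\lambda\Phi)$ for $\lambda\in\C$. Then $J$ is bounded, and \eqref{eq:good} gives
\[
|J(\lambda)|\ll|\lambda|^{-2r}\int_{\|\beta\|\asymp|\lambda|}T(\beta)\,d\beta,
\qquad\text{so}\qquad
\int_\C|J(\lambda)|\,|\lambda|^{2(r+\kappa')-2}\,d^2\lambda<\infty.
\]
For $-1<\operatorname{Re}s<0$, the formula for the Fourier transform of $|z|^{2s}$ gives
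\[
\frac1{\Gamma(s+1)}\int\Psi|\Phi|^{2s}=\frac1{\pi\,\Gamma(-s)}\int_\C J(\lambda)|\lambda|^{-2s-2}\,d^2\lambda.
\]
The left side is holomorphic for $\operatorname{Re}s>-1$, because $J$ is integrable for every $\Psi$. The right side is holomorphic for $-r-\kappa'<\operatorname{Re}s<0$. By (E3) and (E2), $\me_f(F^{-1}(0))\ge r+\kappa'$. Now let $\kappa'\to\kappa$.
\end{proof}

\section{Minor arcs}\label{sec:minor}

In the first three subsections, $A$ is any Hermitian space of dimension $D$, and all forms have degree $d$. A form is \emph{non-singular} if the origin is its only critical point.

\subsection{The complete integral as a Hodge norm}
Let $G$ be non-singular. The operator $\|\nabla G\|^{-2}\sum\overline{\partial_iG}\,\partial_i$ fixes $\e(G)$, and its coefficients are homogeneous of degree $1-d$. Integrating by parts $2D+1$ times outside the unit ball gives, for Schwartz functions $\chi$,
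\begin{equation}\label{eq:parts}
\Bigl|\int_A\chi\,\e(G)\,dx\Bigr|\ll\|\chi\|_{C^{2D+1}},\qquad\text{locally uniformly in }G.
\end{equation}
By the same computation and dominated convergence, there is a number $I(G)$ such that
\begin{equation}\label{eq:limit}
\int_A\chi_j\,\e(G)\,dx\longrightarrow c\,I(G)
\end{equation}
whenever the Schwartz functions $\chi_j$ are bounded in $C^{2D+1}$ and tend to a constant $c$ in $C^\infty_{\rm loc}$. Consequently
\[
I(G\circ\theta)=|\det\theta|^{-2}I(G)\quad(\theta\in\mathrm{GL}(A)),\qquad I(G_1\oplus G_2)=I(G_1)I(G_2).
\]
In one variable, $I(x^d)=\pi\Gamma(1/d)/(d\,\Gamma(1-1/d))>0$.

The relation between such integrals and Hodge metrics is familiar from Landau--Ginzburg theory \cite{CV} and is close to work of Barlet \cite{Ba}. We prove the statement that we need.

\begin{lem}\label{lem:hodge}
Let $d\ge3$. Then $I(G)>0$, and $-\log I$ extends to a plurisubharmonic function on the space of all forms. In particular, $I$ is bounded away from zero on every bounded set of non-singular forms.
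\end{lem}

\begin{proof}
Adding $d$th powers of new variables multiplies $I$ by a positive constant. We may therefore assume that $D=dl$ with $l$ even. Let $Y=\{G=0\}\subset\PP^{D-1}$. Let $\omega=\Omega_0/G^l$, where $\Omega_0$ is the contraction of $dx_1\wedge\dots\wedge dx_D$ with the Euler field, and let $\eta\in H^{D-2}_{\rm prim}(Y)$ be the residue of $\omega$. Below, the $c_i$ are non-zero constants depending only on $d$ and $l$.

\emph{Step 1: $I(G)=c_1\int_Y\eta\wedge\bar\eta$.}
Let $\mu$ be the image under $G$ of the standard measure on the unit sphere. It is rotation invariant. It has a smooth density near $0$, because $G$ is non-singular. Write $\hat\mu(\lambda)=\int\e(\lambda z)\,d\mu(z)$, and let $\chi$ be a cutoff function equal to $1$ near $0$. Polar coordinates and Fourier inversion give
\[
I(G)=\lim_{\ep\to0}\frac1{2\pi d}\int_\C\chi(\ep|\lambda|)\,|\lambda|^{2l-2}\hat\mu(\lambda)\,d^2\lambda=c_2\,(\partial\bar\partial)^{l-1}\mu(0).
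\]
By Taylor expansion of the density, this equals
\[
c_3\operatorname*{Res}_{s=0}\int|z|^{2s-2l}\,d\mu(z)=c_4\operatorname*{Res}_{s=0}\int_{\PP^{D-1}}\rho^{s}\,\omega\wedge\bar\omega,
\qquad \rho=\frac{|G(x)|^2}{\|x\|^{2d}}.
\]

Now consider smooth differential forms divided by powers of a local equation $z$ of $Y$. For two such forms $\xi,\xi'$, the integral $\int\rho^s\xi\wedge\bar\xi'$ has at most simple poles in $s$, since $Y$ is smooth. If $\xi'$ is closed, Stokes' theorem gives
\[
\int\rho^s\,d\xi\wedge\bar\xi'=-s\int\rho^s(\partial\log\rho+\bar\partial\log\rho)\wedge\xi\wedge\bar\xi',
\]
which is holomorphic at $s=0$. So the residue above depends only on the cohomology class of $\omega$ in this complex.

By Leray's residue theory, we may replace $\omega$ by a closed form that is locally $(dz/z)\wedge\eta'+\eta''$, where $\eta',\eta''$ are smooth and $\eta'|_Y$ represents $\eta$. The residue at $s=0$ is then $c_5\int_Y\eta\wedge\bar\eta$.

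\emph{Step 2: positivity and curvature.}
By Griffiths \cite{Gr}, the class $\eta$ spans the smallest non-zero step $H^{D-1-l,l-1}_{\rm prim}(Y)$ of the Hodge filtration. The Hodge--Riemann relations give $I(G)=c_6\|\eta\|^2$ for the Hodge norm. Taking $G=\sum x_i^d$ shows that $c_6>0$.

Along a holomorphic curve of non-singular forms, let $\dot\eta$ be the component of the derivative of $\eta$ in $H^{D-2-l,l}_{\rm prim}(Y)$. By Griffiths transversality and the Hodge--Riemann relations,
\[
-\partial\bar\partial\log\|\eta\|^2=\|\dot\eta\|^2/\|\eta\|^2\ge0.
\]

\emph{Step 3: extension across the discriminant.}
The singular forms make up an irreducible hypersurface $\Delta$. Those for which $Y$ has a single node and no other singularity form a smooth, connected, dense open subset $\Delta^\circ$. Since $\dim Y$ is even, the monodromy around $\Delta^\circ$ has order two.

On a local double cover with ramification divisor $w=0$, the period map therefore extends holomorphically \cite{Sc}. So the Hodge norm is comparable with the Euclidean norm in a flat frame. By regularity of the Gauss--Manin connection, $\eta=w^j\eta_0$, where $\eta_0$ is holomorphic and does not vanish identically on $w=0$. The integer $j$ is constant along $\Delta^\circ$.

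We claim that $j\le0$. Divide the variables into $l$ blocks of size $d$, and let $z_i$ be the product of the variables in block $i$. Then $G_0=z_1+\dots+z_l$ lies in $\Delta$, as $d\ge3$. Consider the set of $x$ such that $z_i\ge0$, $\sum z_i=1$, and the variables in each block have equal absolute values. It is a join of $l$ tori, and defines a $(D-1)$-cycle $\Sigma$ in $\PP^{D-1}\setminus\{G_0=0\}$. Integrating over the tori and then over the simplex gives
\[
\int_\Sigma\frac{\Omega_0}{G_0^l}=\pm\frac{d\,(2\pi i)^{l(d-1)}}{(l-1)!}\ne0.
\]
For non-singular $G$ near $G_0$, the integral $\int_\Sigma\omega$ is thus a period of $\eta$ that is bounded away from zero. Since $\Delta^\circ$ has points arbitrarily near $G_0$, the claim follows.

Hence $-\log I$ is locally bounded above along $\Delta^\circ$, outside the zero set of $\eta_0$, and extends across those points. Plurisubharmonic functions extend across analytic sets of codimension at least two \cite{GR}. This disposes first of the remaining points of $\Delta^\circ$, and then of $\Delta\setminus\Delta^\circ$.
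\end{proof}

\subsection{The Gaussian integral}
For an arbitrary form $G$ on $A$, put
\[
S(G)=\pi^{-D}\int_A\exp(-\|x\|^2)\,\e(G(x))\,dx.
\]
This function is continuous and unitarily invariant, and $|S|\le S(0)=1$.

\begin{prop}\label{prop:gauss}
We have $S(G)>0$ for all $G$. The function $u=-\log S$ is plurisubharmonic, and
\begin{equation}\label{eq:growth}
0\le u(G)\le\frac{2D}{d}\log^+\|G\|+O(1).
\end{equation}
\end{prop}

\begin{proof}
For $d=2$, regard $G$ as a symmetric matrix. Diagonalizing the form by a unitary substitution gives $u=\frac12\log\det(1+4GG^*)$. The determinant is a sum of squares of absolute values of minors, and the result follows.

For $d\ge3$, we produce the Gaussian weight from auxiliary variables in two steps.

\emph{Step 1: a weight with polynomial decay.}
For $x\in\C$, let $w(x)=\int_\C\e(y^d+x^{d-1}y)\,d^2y$, defined using cutoffs as in \eqref{eq:limit}. The convergence is locally uniform in $x$. The function $w$ is continuous, is invariant under multiplying $x$ by $d$th roots of unity, and has $w(0)>0$. The critical points of $y^d+y$ are non-degenerate, so stationary phase gives
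\[
w(x)=|x|^2\int_\C\e\bigl(x^d(y^d+y)\bigr)\,d^2y\ll|x|^{2-d}\qquad(|x|\ge1).
\]
Let $p$ be the probability density proportional to $|w|^8$. Its moment of order $2d-2$ is finite, since $8(d-2)>2d$.

For a form $H$ in any number of variables, put
\[
S_p(H)=\int\prod_ip(x_i)\,\e(H(x))\,dx,
\qquad
\widetilde H=H(x)+\sum_i\sum_{j=1}^8(-1)^j\bigl(y_{ij}^d+x_i^{d-1}y_{ij}\bigr).
\]
For general $H$, Bertini's theorem shows that the critical points of $\widetilde H$ have $x=0$, and hence also $y=0$. So $\widetilde H$ is non-singular. Integrating first over $y$ in \eqref{eq:limit} gives $S_p(H)=c\,I(\widetilde H)$ with a constant $c>0$. By Lemma~\ref{lem:hodge} and the continuity of $S_p$, the function $S_p$ is positive everywhere and $-\log S_p$ is plurisubharmonic.

We also need a growth estimate. Split the variables as $(x',x'')$ with $x'\in\C^D$. Then
\begin{equation}\label{eq:lower}
S_p\bigl(H(x'/\sigma,x'')\bigr)\gg|\sigma|^{2D}
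\end{equation}
for $0<|\sigma|\le1$ and $H$ in a bounded set. Indeed, substituting $\sigma x'$ for $x'$ brings the associated enlarged form into a bounded set, and multiplies $I$ by $|\sigma|^{-2D}$. Lemma~\ref{lem:hodge} gives \eqref{eq:lower} for general $H$, and continuity gives it for all $H$.

\emph{Step 2: the central limit theorem.}
Put $b(x)=\int p(y)\,\e(c'xy^{d-1})\,d^2y$ for a constant $c'>0$, so that $|b|\le1$. The means of $y^{d-1}$ and $y^{2d-2}$ with respect to $p$ vanish, by invariance under $d$th roots of unity. For suitable $c'$, we thus have $b(x)=1-|x|^2+o(|x|^2)$.

For $\ep>0$ and an integer $K\ge1$, define
\[
S_{\ep,K}(G)=\pi^{-D}\int\prod_{i=1}^D\frac{p(\ep x_i)}{p(0)}\,b\Bigl(\frac{x_i}{\sqrt K}\Bigr)^K\e(G(x))\,dx.
\]
Up to a positive constant, this is the value of $S_p$ at the form
\[
G(x/\ep)+\frac{c'}{\ep\sqrt K}\sum_{i=1}^D\sum_{j=1}^Kx_iy_{ij}^{d-1}.
\]
So $u_{\ep,K}=-\log S_{\ep,K}$ is plurisubharmonic. Taking $\lambda=\sigma^{-d}$ in \eqref{eq:lower} shows that, for fixed $\ep$, $K$ and $G$,
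\[
u_{\ep,K}(\lambda G)\le(2D/d)\log|\lambda|+O(1)\qquad(|\lambda|\to\infty).
\]

Let $K\to\infty$ and then $\ep\to0$. By dominated convergence, the weights tend to $\exp(-\|x\|^2)$ in $L^1$. Hence a sequence of the $S_{\ep,K}$ converges uniformly to $S$. Along this sequence, eventually $u_{\ep,K}\le1$ on a fixed ball $\|G\|\le\rho_0$. The maximum principle on complex lines through $0$ then gives
\[
u_{\ep,K}(G)\le1+(2D/d)\log^+(\|G\|/\rho_0).
\]
It follows that $S>0$, that \eqref{eq:growth} holds, and that $u$ is a locally uniform limit of plurisubharmonic functions.
\end{proof}

\subsection{Oscillatory integral estimates}

\begin{lem}\label{lem:estimates}
Let $G$ be a form on $A$.
\begin{enumerate}
\item For every subspace $A'\subset A$, we have $u(G)\ge u(G|_{A'})$.
\item If $G$ is non-singular, then $u(\lambda G)\ge(2D/d)\log|\lambda|-O(1)$ for $|\lambda|\ge1$, locally uniformly in $G$.
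\item Let $\varpi\colon A\to\C^N$ be a linear surjection with kernel $A'$, and let $F$ be a non-singular form on $\C^N$. Then for all $\rho>0$,
\[
\max_{|\lambda|=\rho}u(G+\lambda F\circ\varpi)\ge\frac{2N}d\log\rho+u(G|_{A'})-O_{F,\varpi}(1).
\]
\item There is an integer $p$ with the following property. For $\psi$ smooth and supported in a fixed compact subset of $A\setminus0$, we have $|\int\psi\,\e(G)\,dx|\ll\|\psi\|_{C^p}S(G)$, uniformly in $G$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i) and (iii), write $x=(x',x'')\in A'\oplus A'^\perp$.

(i) The function $s\mapsto u(G(x',sx''))$ is subharmonic and depends only on $|s|$. So its value at $1$ is at least its value at $0$, which is $u(G|_{A'})$.

(ii) Substitute $\lambda^{-1/d}x$ for $x$ and apply \eqref{eq:parts}.

(iii) Integrate over $x'$, substitute $\lambda^{-1/d}x''$ for $x''$, and apply \eqref{eq:limit}. This gives
\[
|\lambda|^{2N/d}S(G+\lambda F\circ\varpi)\longrightarrow c\,S(G|_{A'})\qquad(\lambda\to\infty),
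\]
where $c=\pi^{-N}I(F\circ\varpi|_{A'^\perp})$. We have $c>0$, by Lemma~\ref{lem:hodge} if $d\ge3$ and by diagonalization if $d=2$. Now apply the maximum principle on $|\lambda|\ge\rho$ to the subharmonic function $u(G+\lambda F\circ\varpi)-(2N/d)\log|\lambda|$.

(iv) Let $\nu\colon A\to\Sym^dA$ be the map $x\mapsto x^d$, with the norm chosen so that $\|\nu(x)\|=\|x\|^d$. Put $p=\dim_{\mathbb R}\Sym^dA+1$. Averaging $\psi$ over the $d$th roots of unity does not change the integral. The map $\nu$ embeds the quotient of $A\setminus0$ by these roots of unity as a closed submanifold of $\Sym^dA\setminus0$. We may therefore assume that $\psi=\Psi\circ\nu$, with $\Psi$ supported in a fixed compact set and $\|\Psi\|_{C^p}\ll\|\psi\|_{C^p}$.

Fourier inversion on $\Sym^dA$ gives integrals over the space of forms $H$:
\[
\psi(x)=\int\widehat\Psi(H)\,\e(H(x))\,dH,\qquad
\exp(-\|x\|^2)=\int\varrho(H)\,\e(H(x))\,dH.
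\]
Here $\varrho$ is the density of an isotropic stable law of index $2/d\le1$. It satisfies $\varrho(H)\asymp(1+\|H\|)^{1-p-2/d}$ by \cite{BG}. Hence $|\widehat\Psi|\ll\|\psi\|_{C^p}\varrho$.

By Proposition~\ref{prop:gauss} and rescaling, $S^\ep(G)=\int\exp(-\ep\|x\|^2)\e(G)\,dx$ is positive for all $G$ and all $\ep>0$. Therefore
\begin{align*}
\Bigl|\int\psi(x)\exp(-\ep\|x\|^2)\e(G)\,dx\Bigr|
&=\Bigl|\int\widehat\Psi(H)S^\ep(G+H)\,dH\Bigr|\\
&\ll\|\psi\|_{C^p}\int\varrho(H)S^\ep(G+H)\,dH
=\|\psi\|_{C^p}S^{1+\ep}(G).
\end{align*}
Letting $\ep\to0$ finishes the proof.
\end{proof}

\subsection{The critical locus of a minor phase}
We return to the notation of Section~\ref{sec:setup}. The next lemma is a higher genus counterpart of the codimension estimate in \cite{HL2}.

\begin{lem}\label{lem:critical}
If $\beta_0$ is minor, then $F_{\beta_0}$ is non-singular on some subspace of $A$ of dimension $N\gamma$.
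\end{lem}

\begin{proof}
Let $W\subset H^0(L^{d-1})$ be the space of sections $w$ with $\beta_0(w\,H^0(L))=0$. A point $x\in A$ is critical for $F_{\beta_0}$ exactly when every $\partial_iF(x)$ lies in $W$.

By Serre duality, $\beta_0$ defines a non-split extension
\[
0\longrightarrow K_C\otimes L^{-1}\longrightarrow\mathcal E\longrightarrow L^{d-1}\longrightarrow0,
\]
and its cohomology sequence identifies $H^0(\mathcal E)$ with $W$. The sections $\partial_iF(f)$ lie in $W$. They have no common zero, because $f$ generates $L$ and $X$ is smooth.

So the subsheaf of $\mathcal E$ generated by global sections surjects onto $L^{d-1}$. It has rank two, since otherwise it would split the extension. Thus there is an injection $\mathcal O_C^2\to\mathcal E$ with torsion cokernel, and $h^1(\mathcal E)\le2g$. As $\chi(\mathcal E)=(d-2)e$, we obtain
\[
\dim W\le(d-2)e+2g\le(d-1)(h-\gamma).
\]

Let $q\in C$ be general, and let $x$ be a critical point that vanishes to order at least $h-\gamma$ at $q$. By Lemma~\ref{lem:wronskian}, every $\partial_iF(x)$ is zero, so $x=0$. The critical locus is therefore a cone that meets a subspace of dimension $N\gamma$ only at the origin. It has codimension at least $N\gamma$, and by Bertini's theorem a general subspace of dimension $N\gamma$ has the required property.
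\end{proof}

\section{Putting everything together}\label{sec:together}

\subsection{The minor arc integral}

\begin{proof}[Proof of Proposition~\ref{prop:minor}]
By Lemma~\ref{lem:estimates}(iv), it suffices to show that $S(F_\beta)\|\beta\|^{2\kappa'}$ is integrable on an open cone around $\beta_0$.

Choose an affine hyperplane $\Pi\subset R^\vee$ with $\beta_0\in\Pi$ and $0\notin\Pi$. Write $\beta=\theta/\tau$, with $(\theta,\tau)$ in a small neighbourhood $U$ of $(\beta_0,0)$ in $\Pi\times\C$. The holomorphic volume form of $R^\vee$ is a constant multiple of $\tau^{-r-1}d\tau\wedge d\theta$. Choose a real number $B\ge Nh/d$ such that $B-r-1-\kappa'$ is a non-negative integer, and put
\[
\varphi=\tfrac12u(F_\beta)+B\log|\tau|,\qquad \phi=\tau^{B-r-1-\kappa'}.
\]
By Proposition~\ref{prop:gauss}, $\varphi$ is bounded above and extends to a plurisubharmonic function on $U$. We must show that $|\phi|^2\exp(-2\varphi)$ is locally integrable, and we use Lemma~\ref{lem:bfj}.

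Let $E$ be a divisor over $U$ and put $m=\ord_E\tau$. If $m=0$, then $v_E(\varphi)=0$, because $\varphi$ is continuous where $\tau\ne0$. So assume that $m>0$, and write $v_E(\varphi)=Bm-\ell$. We will show that $\ell\ge0$ and
\begin{equation}\label{eq:goal}
\ell+a(E)-(r+1)m\ge\kappa m.
\end{equation}
This suffices, as it gives
\[
\ord_E\phi+a(E)-v_E(\varphi)\ge(\kappa-\kappa')m\ge\frac{\kappa-\kappa'}B\,v_E(\varphi).
\]

Take coordinates $(t,z_1,\dots,z_{r-1})$ at a general point $P$ of $E=\{t=0\}$. Near $P$ we have $|\tau|\asymp|t|^m$, so \eqref{eq:siu} becomes
\begin{equation}\label{eq:upper}
u(F_\beta)\le2\ell\log(1/|t|)+O(1).
\end{equation}
By Lemma~\ref{lem:critical} and Lemma~\ref{lem:estimates}(i) and (ii), we have $u(F_\beta)\ge(2N\gamma/d)\log(1/|\tau|)-O(1)$, provided that $U$ was chosen small enough. Hence
\begin{equation}\label{eq:first}
\ell\ge\frac Nd\,\gamma m.
\end{equation}
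We obtain a second lower bound for $\ell$ by moving $\beta$.

\emph{Step 1: how far $\beta$ can move.}
Consider the $r\times r$ matrix with columns $t\partial_t\beta,\partial_{z_1}\beta,\dots,\partial_{z_{r-1}}\beta$. Its entries have poles of order at most $m$ along $E$, and its determinant has order $a(E)-(r+1)m$. Put it in Smith normal form over the discrete valuation ring $\C\{t,z\}_{(t)}$.

After moving $P$ along $E$, we obtain holomorphic vector fields $\xi_0,\dots,\xi_{r-1}$ tangent to $E$, and a holomorphic frame $b_0,\dots,b_{r-1}$ of $R^\vee$ near $P$, such that
\begin{equation}\label{eq:radii}
\xi_j\beta=t^{-m_j}b_j,\qquad m_0\le\dots\le m_{r-1}\le m,\qquad\sum_jm_j=(r+1)m-a(E).
\end{equation}

For $q\in C$, write $R_j=H^0(L^d(-jq))$. The common kernel of $b_j(P),\dots,b_{r-1}(P)$ in $R$ has dimension $j$. By Lemma~\ref{lem:wronskian}, we can choose $q$ so that this kernel meets $R_j$ trivially for every $j$, and so that $H^0(L(-hq))=0$. Then the restrictions of $b_j,\dots,b_{r-1}$ span $R_j^\vee$ near $P$.

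Fix a local coordinate and a trivialization of $L$ at $q$, and let $\mathrm{ev}_j\in R_j^\vee$ be the $j$th Taylor coefficient. Write $\mathrm{ev}_j=\sum_{i\ge j}c_{ij}\,b_i|_{R_j}$ with holomorphic functions $c_{ij}$. The vector field $\zeta_j=\sum_{i\ge j}c_{ij}t^{m_i-m_j}\xi_i$ is holomorphic and tangent to $E$, and it satisfies
\begin{equation}\label{eq:field}
(\zeta_j\beta)|_{R_j}=t^{-m_j}\mathrm{ev}_j.
\end{equation}

\emph{Step 2: one block at a time.}
Put $A_i=H^0(L(-iq))^N$, so that $A=A_0\supset\dots\supset A_h=0$. For $i<h$, the $i$th Taylor coefficient is a surjection $\varpi_i\colon A_i\to\C^N$ with kernel $A_{i+1}$. Note that $di\le r-1$, and that
\[
F(A_i)\subset R_{di},\qquad \mathrm{ev}_{di}\circ F=F\circ\varpi_i\quad\text{on }A_i.
\]
For $y\notin E$ near $P$, put $u_i(y)=u(F_{\beta(y)}|_{A_i})$. In particular, $u_h=0$.

Let $y(s)$ be the flow of $\zeta_{di}$ starting at $y$, for complex times $|s|\le\ep$, where $\ep$ is small and fixed. Since $\zeta_{di}$ is tangent to $E$, we have $t(y(s))=t(y)(1+O(\ep))$. By \eqref{eq:field},
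\[
F_{\beta(y(s))}|_{A_i}=F_{\beta(y)}|_{A_i}+\lambda(s)\,F\circ\varpi_i,
\qquad
\lambda(s)=t(y)^{-m_{di}}s\,(1+O(\ep)).
\]
By Rouch\'e's theorem, $\lambda(s)$ takes every value of modulus $\frac\ep2|t(y)|^{-m_{di}}$.

Write $m_j^+=\max(m_j,0)$. We claim that some $s$ with $|s|\le\ep$ satisfies
\[
u_i(y(s))\ge u_{i+1}(y)+\frac{2N}d\,m_{di}^+\log\frac1{|t(y)|}-O(1).
\]
If $m_{di}>0$, this is Lemma~\ref{lem:estimates}(iii). Otherwise take $s=0$ and use Lemma~\ref{lem:estimates}(i).

Apply this successively for $i=h-1,\dots,0$, starting each flow where the previous one ended. For small $\ep$, we arrive at a point $y'$ where \eqref{eq:upper} holds, with $|t(y')|\asymp|t(y)|$ and
\[
u(F_{\beta(y')})\ge\frac{2N}d\sum_{i=0}^{h-1}m_{di}^+\log\frac1{|t(y)|}-O(1).
\]
Letting $t(y)\to0$ gives
\begin{equation}\label{eq:second}
\ell\ge\frac Nd\sum_{i=0}^{h-1}m_{di}^+.
\end{equation}

\emph{Step 3: conclusion.}
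For $j\le d(h-1)$ we have $m_j\le m_{di}^+$ with $i=\lceil j/d\rceil$. Exactly $r-1-d(h-1)=(d-1)g$ indices remain, and for these $m_j\le m$. By \eqref{eq:second},
\[
\sum_jm_j\le d\sum_{i=0}^{h-1}m_{di}^++(d-1)gm\le\frac{d^2}N\,\ell+(d-1)gm.
\]
Since $N>d^2$, we can combine this with \eqref{eq:radii} and \eqref{eq:first} to get
\[
\ell+a(E)-(r+1)m\ge\Bigl(1-\frac{d^2}N\Bigr)\ell-(d-1)gm\ge\Bigl(\frac{N-d^2}d\,\gamma-(d-1)g\Bigr)m=\kappa m.
\]
This is \eqref{eq:goal}.
\end{proof}

The proof of Theorem~\ref{thm:main} is now complete.

\subsection{The Fermat hypersurface}

\begin{proof}[Proof of Theorem~\ref{thm:fermat}]
Choose $\zeta$ with $\zeta^d=-1$. Put $v=(x_0-\zeta x_1,\,x_2-\zeta x_3)$ and $z=(x_4,\dots,x_n)$. Then $F=\sum x_i^d$ lies in the ideal $(v)+(z)^d$.

Work on a smooth atlas $Y$ of $\mathcal M_{g,0}(\PP^n,e)$, as in Section~\ref{sec:reduction}, and let $M\subset Y$ be the preimage of $\M$. Let $W\subset M$ be the locus of maps to the line $v=z=0$. It is non-empty, because line bundles of degree $e\ge2g$ are globally generated. Locally it is defined by $2h$ coordinates coming from $v$ and $(N-4)h$ coordinates coming from $z$.

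Along $W$, the Jacobian of the $r$ equations of $M$ has rank at most $2h$. Since $r-2h=(d-2)e+g-1>0$ and $M$ has codimension $r$, the locus $W$ lies in the singular locus of $M$. As $M$ is canonical, $\mld(W;M)\ge1$.

Now give weight $d$ to the $v$-coordinates and weight $1$ to the $z$-coordinates. The resulting monomial valuation has log discrepancy $2dh+(N-4)h$ on $Y$, and takes a value at least $d$ on each equation of $M$. By \eqref{eq:adj},
\[
1\le\mld(W;M)\le(N+2d-4)h-dr=\delta.\qedhere
\]
\end{proof}

\begin{rem}\label{rem:barrier}
By \eqref{eq:growth}, $S(F_\beta)\gg\|\beta\|^{-2Nh/d}$ for large $\beta$. So our majorant can be integrable on an open cone only if $Nh>dr$, which for $g\ge1$ forces $n\ge d^2$. This lower bound reflects the origin of $A$, which does not correspond to a map. To reach $n=d^2-2d+4$, one would need an additional saving from the fact that $\psi$ is supported near $f$.
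\end{rem}

\end{document}
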